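\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bD}{\mathbb D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}

\title{Special families of elliptic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the families of elliptic surfaces whose periods fill an open
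subset of a Hermitian symmetric domain, when $\chi(\cO_S)$ is large compared
to the genus of the base. They are the quadratic twists of a varying elliptic
curve by a fixed double cover. This proves, in that range, the analogue for
elliptic surfaces of Oort's conjecture on Shimura varieties in the Torelli
locus. The singular fibers are arbitrary.
\end{abstract}

\maketitle

\section{Introduction}

A family of varieties is at its most tractable when its periods dominate a
Shimura variety. Such families are expected to be rare. For curves, Oort
conjectured that in large genus no positive-dimensional Shimura variety is
generically contained in the Torelli locus \cite{MO}. We will prove the
corresponding statement for elliptic surfaces, where exactly one exception
has to be allowed.

Let $S\to C$ be a relatively minimal elliptic surface with a section, over a
curve of genus $g$, and suppose that $d=\chi(\cO_S)$ is positive. We write
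$F_{g,d}$ for the moduli space and $p=d+g-1$ for the geometric genus. The
period maps of $F_{0,2}$ and $F_{1,1}$ dominate Shimura varieties, by the
theory of K3 surfaces and by a theorem of Engel, Greer and Ward \cite{EGW}.
When $p\geq 2$, Griffiths transversality prevents dominance over the whole
period domain. It does not prevent a subvariety of $F_{g,d}$ from dominating
a Shimura variety inside the period space.

To make this precise, let $G\subset O(H^2(S,\R))$ be a connected semisimple
Lie subgroup whose Lie algebra $\mathfrak g$ is a real sub-Hodge structure of
$\operatorname{End}H^2(S,\R)$ of type $\{(-1,1),(0,0),(1,-1)\}$. The
$G$-orbit $\bD_G$ of the Hodge structure of $S$ is a Hermitian symmetric
domain, embedded horizontally.

\begin{definition}
A holomorphic family of elliptic surfaces over a connected manifold is
{\it special} if, over some nonempty open set, its local period map is a
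submersion to some $\bD_G$ of positive dimension.
\end{definition}

No rationality is required of $G$. So the definition covers algebraic families
dominating Shimura varieties or their weakly special subvarieties, and it
covers analytic germs as well.

Every $F_{g,d}$ contains special families. Fix a double cover
$\widetilde C\to C$ with $2d$ branch points, and resolve
$(E\times\widetilde C)/\{\pm1\}$, where $E$ is a varying elliptic curve. The
variable part of $H^2$ is $H^1(E)\otimes H^1(\widetilde C)^-$, and
$G=SL_2(\R)$. We say that such a family is of {\it product type}. Our main
result is:

\begin{theorem}\label{main}
There is an absolute constant $c$ with the following property. If
$d\geq c(g+1)$, then every special family in $F_{g,d}$ is of product type
over a nonempty open subset of its base.
\end{theorem}

\begin{corollary}\label{cor}
Suppose that $d\geq c(g+1)$.
\begin{enumerate}
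\item No family in $F_{g,d}$ whose general member has a singular fiber of
type other than $I_0^*$ is special. In particular, no family of
non-isotrivial elliptic surfaces is special.
\item For no family of double covers of genus $g$ curves with $2d$ branch
points is the Prym period map a submersion to a positive-dimensional totally
geodesic complex submanifold of Siegel space.
\end{enumerate}
\end{corollary}

\begin{remark}
Some lower bound on $d$ is necessary. Besides $F_{0,2}$ and $F_{1,1}$, the
twists of a fixed elliptic curve by all curves of genus $2$ form a special
family in $F_{0,3}$. Our constant $c$ is effective but very large, and the
proof gives nothing when $d$ is small compared to $g$.
\end{remark}

\begin{remark}
The Andr\'e--Oort conjecture for variations of Hodge structure \cite{Kl}
predicts that an algebraic family with Zariski dense CM points is special or
has constant periods. Granting it, Theorem \ref{main} implies that the
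non-isotrivial surfaces in $F_{g,d}$ realize only finitely many CM Hodge
structures when $d\geq c(g+1)$. We do not prove this arithmetic statement
unconditionally.
\end{remark}

Every tangent vector to $\bD_G$ is tangent to an arc along which the periods
are polynomials of degree at most two in the parameter $\lambda$. To prove
Theorem \ref{main}, we classify the families lying over such arcs. Their base
curves sweep out a surface $X$. We multiply the periods of the elliptic fibers
by polynomials in $\lambda$, and find many normal functions on $X$ for the
resulting local system. A Wronskian inequality then shows that the
differential operators annihilating these functions have a common
characteristic direction of high multiplicity. This direction is a foliation
of low degree on $X$, tangent to almost all of the discriminant. Finally, the
holomorphic $2$-forms provide enough first integrals of the foliation to
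trivialize $X$.

\subsection*{History of the result}
The dominance theorem of \cite{EGW} was reproved by Greer and Zhang
\cite{GZ}, and Alexeev and Zhang \cite{AZ} have shown that the period map of
$F_{1,1}$ has degree $121576$. For large $p$, Shepherd-Barron \cite{SB}
described the derivative of the period map at a general surface and proved a
generic Torelli theorem. Special families are typically contained in proper
subvarieties of moduli, so results about the general surface do not control
them. Moonen \cite{Mo2} raised the question of a surface analogue of Coleman's
conjecture and constructed special families of surfaces with $p_g=1$.

For curves, Moonen \cite{Mo1} classified the special families which consist of
all cyclic covers of $\mathbb P^1$ of a given type. Colombo, Frediani and Ghigi
\cite{CFG} bounded the dimension of totally geodesic germs in the Torelli
locus using the second fundamental form. Lu and Zuo \cite{LZ} used slope
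inequalities to exclude Shimura curves from the hyperelliptic locus in genus
greater than $7$. The case $g=0$ of Corollary \ref{cor}(2) recovers their
theorem in large genus.

Our method is different, and has classical sources. Applying a Picard--Fuchs
operator to a normal function to get a single-valued section is the idea of
Manin \cite{Ma}. The degree count is a two-variable form of the Pl\"ucker
formulas. Multiplication by auxiliary polynomials is borrowed from the
Siegel--Shidlovsky method in transcendence theory.

\section{Straight families}

Let $\mathcal S\xrightarrow{\pi}X\to\Delta$ be a family of elliptic surfaces
$S_\lambda\to C_\lambda$ in $F_{g,d}$ over a disk with coordinate $\lambda$.
We assume that it is {\it equisingular}: the reduced discriminant $D\subset X$
is a disjoint union of $\nu$ sections, and the Kodaira type is constant along
each of them. Note that $\nu\leq12d$.

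\begin{definition}
The family is {\it straight} if there is a nonzero
$N\in\mathfrak{so}(H^2(S_0,\C))$ of Hodge type $(-1,1)$ such that
$H^{2,0}(S_\lambda)=\exp(\lambda N)H^{2,0}(S_0)$.
\end{definition}

Theorem \ref{main} will be deduced from:

\begin{theorem}\label{straight}
If $d/(g+1)$ is larger than an absolute constant, then every straight family
is of product type over some subdisk.
\end{theorem}

We first recall the local theory, for which see \cite{Ko,CZ}. Let $L$ be the
Hodge line bundle on $X$, of degree $d$ on each $C_\lambda$. On
$\iota\colon X^\circ=X\setminus D\hookrightarrow X$ we have the local system
$V=R^1\pi_*\C$ and the flat bundle $\cH=V\otimes\cO$. The symplectic form
$\langle\,,\rangle$ identifies $\cH/L$ with $L^{-1}$. A {\it period} is the
image in $L^{-1}$ of a local flat section of $\cH$.

Take coordinates $(x,\lambda)$ near a component $\{x=0\}$ of $D$, and
trivialize $L$ by a generator $\omega$. The periods are then the coefficients
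of $\omega$ in flat frames, and each has the form
\begin{equation}\label{local}
x^{-\alpha}(h_1+h_2\log x),\qquad h_1,h_2\textrm{ holomorphic in }
(x^{1/12},\lambda).
\end{equation}
Here $\alpha=0$ for type $I_b$, $\alpha=\frac12$ for type $I_b^*$, and
$\alpha$ is one twelfth of the Euler number of the fiber in the other cases.
Some period is $x^{-\alpha}$ times a unit. For type $I_b$ another period grows
like $\log x$, and for all other types $V$ has no local invariants. We have
$\alpha\leq\frac56$, so a single-valued period is holomorphic. Also
\begin{equation}\label{alpha}
\textstyle\sum\alpha\leq d,\quad\textrm{with equality if and only if $j$ is
constant on the curves }C_\lambda.
\end{equation}
In the case of equality, it follows that $\nu\geq\frac65d$.

The local monodromy $T$ is real and nontrivial, while $L\cap\overline L=0$.
Hence $T$ fixes no nonzero vector of $L$. For the same reason
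$(T-1)V\not\subset L$, so some period is not fixed by $T$. The global monodromy
of $V$ is either irreducible or cyclic of order $2,3,4$ or $6$. In both cases
$V$ is semisimple and has no invariants.

The orthogonal complement in $H^2(S_\lambda,\C)$ of the section and the fiber
components is $H=H^1(C_\lambda,\iota_*V)$, which we regard as independent of
$\lambda$. We have $H^{2,0}=H^0(C_\lambda,K\otimes L)$, and the projection
$H\to H^{0,2}=H^1(C_\lambda,L^{-1})$ is induced by $\iota_*V\to L^{-1}$.

From now on the family is straight. Put $A=H^{2,0}(S_0)$. For each $a\in A$
there is a section $f_a$ of $K_{X/\Delta}\otimes L$ whose class in $H$ is
\begin{equation}\label{quadratic}
[f_a]=a+\lambda Na+\tfrac12\lambda^2N^2a.
\end{equation}
Since $N$ is skew and nonzero, $N|_A\neq0$, so the periods are not constant.
Define $e=\rk N|_A+\rk N^2|_A$.

\begin{lemma}\label{nu}
We have $e\leq2p$ and $\nu\geq d-g+\frac14e$.
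\end{lemma}

\begin{proof}
The first inequality is clear. The subspace $NA\subset H$ has type $(1,1)$ and
dimension at least $e/2$. So $2p+e/2\leq\dim H\leq2\nu+4g-4$.
\end{proof}

Fix an integer $n\geq20$. Later we will also choose an integer $k$, bounded in
terms of $n$. We write $o(d)$ for any quantity whose absolute value is at most
$g+1$ times a constant depending only on $n$ and $k$. We always assume that
$d/(g+1)$ is large compared to these constants.

Let $\cV\subset L^{-1}|_{X^\circ}$ be the local system spanned by the products
$\lambda^i\varpi$, where $\varpi$ is a period and $0\leq i\leq n$. It is a
quotient, and hence a direct summand, of $V^{\oplus(n+1)}$. Let $s\leq2n+2$ be
its rank, and let
$$\kappa=\sum(s-\dim\cV^T)$$
be its conductor, the sum being over the components of $D$. Then
$$\dim H^1(X,\iota_*\cV)=\kappa+s(2g-2),\qquad(n+1)\nu\leq\kappa\leq s\nu.$$
For the lower bound on $\kappa$, note that if $T\varpi\neq\varpi$, then the
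$\lambda^i\varpi$ are independent modulo $\cV^T$.

Since $\iota_*\cV\subset L^{-1}$ and $H^0(X,L^{-1})=0$, we may define
$$W:=H^0(X,L^{-1}/\iota_*\cV)
=\ker\big(H^1(X,\iota_*\cV)\to H^1(X,L^{-1})\big),\qquad r:=\dim W.$$
An element of $W$ is given near every point of $X$ by a {\it holomorphic}
section $z$ of $L^{-1}$, well defined modulo $\cV$. These are our normal
functions.

\begin{lemma}\label{many}
We have $\kappa-r\leq(n+1)d+e+o(d)$ and $d\leq r\leq12sd+o(d)$.
\end{lemma}

\begin{proof}
By relative Serre duality, $H^1(X,L^{-1})$ embeds in
$\operatorname{Hom}(A,\cO(\Delta))$. The image of $H^1(X,\iota_*\cV)$ is
spanned by the maps
$$a\mapsto\lambda^i\,(v\cdot[f_a]),\qquad v\in H,\quad0\leq i\leq n.$$
By \eqref{quadratic}, these are $A^*$-valued polynomials of degree at most
$n+2$. Their coefficients of $\lambda^{n+1}$ and $\lambda^{n+2}$ vanish on
$\ker N|_A$ and $\ker N^2|_A$, respectively. So the image has dimension at most
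$(n+1)p+e\leq(n+3)p$. This gives the first inequality, and the upper bound on
$r$ follows from $\kappa\leq12sd$.

If $j$ is nonconstant on the curves $C_\lambda$, then $\cV=V^{\oplus(n+1)}$
and $r\geq2(n+1)p-(n+3)p\geq d$. Otherwise $\nu\geq\frac65d$, and
$r\geq\frac65(n+1)d-(n+3)d-o(d)\geq d$.
\end{proof}

\section{A Wronskian inequality}

Let $\cZ\subset L^{-1}|_{X^\circ}$ be the local system spanned by $\cV$ and all
the normal functions $z$. It has rank $s+r$, and the monodromy is trivial on
$\cZ/\cV$. Let $\cD_k$ be the sheaf of holomorphic differential operators
$L^{-1}\to L^{-1}$ of order at most $k$ on the surface $X$. Denote by
$$I_k\subset J_k\subset\cD_k$$
the annihilators of $\cZ$ and $\cV$, respectively. By \eqref{local}, they are
locally kernels of maps between free $\cO_X$-modules of finite rank, even along
$D$. So they are coherent, with torsion-free quotients.

Recall that for a finite-dimensional space of holomorphic functions, the
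generic rank of the $k$-jets increases strictly with $k$ until it reaches the
dimension of the space. In particular $\cD_k/J_k$ has rank $s$ for $k\geq s-1$.

Only finitely many values of $k$ will be used. Let $C$ be a general fiber of
$X\to\Delta$. Then all the quotients above are locally free along $C$, and the
jets of $\cV$ and $\cZ$ have their generic ranks at a general point of $C$.
Define
$$\cE_k:=(\cD_k/I_k)|_C,\qquad\rho_k:=\rk\cE_k.$$
These are vector bundles on $C$, and $\cE_{k-1}$ is a subsheaf of $\cE_k$.

\begin{proposition}\label{wronskian}
For $k\geq2n+2$ we have
$$\deg\cE_k+\rho_kd\leq(k+1)\big((n+1)d+e\big)+48(n+1)^2d+o(d).$$
\end{proposition}

\begin{proof}
Let $\varpi_1,\dots,\varpi_s$ be a basis of $\cV$. The Wronskian
$P_1\wedge\dots\wedge P_s\mapsto\det(P_a\varpi_b)$ is a nonzero multivalued map
$\det(\cD_k/J_k)|_C\to L^{-s}$, whose twelfth power is single-valued. Near a
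point of $D$, choose the basis to contain a basis of $\cV^T$. The
corresponding columns are holomorphic, and the other columns are
$O(|x|^{-k-1})$ by \eqref{local}. Therefore
$$\deg(\cD_k/J_k)|_C\leq(k+1)\kappa-sd.$$
So the vector bundle $B=(J_k/I_k)|_C$, of rank $\rho_k-s$, satisfies
\begin{equation}\label{degB}
\deg(B^*\otimes L^{-1})\leq(k+1)\kappa-\deg\cE_k-\rho_kd.
\end{equation}

A normal function $z\in W$ defines a holomorphic section
$\varphi_z\colon P\mapsto Pz$ of $B^*\otimes L^{-1}$. By the definition of
$I_k$, these sections generate the bundle at a general point. Choose a
nonconstant function $t\colon C\to\mathbb P^1$ of degree at most $g+1$. We
claim that
\begin{equation}\label{inject}
W\otimes\C[t]_{\leq k-s}\to H^0\big(C,B^*\otimes L^{-1}(k\,t^*\infty)\big),
\qquad z\otimes t^i\mapsto t^i\varphi_z,
\end{equation}
is injective.

Suppose that $\sum t^iPz_i=0$ on $C$ for all local sections $P$ of $J_k$. Near
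a general point of $C$, trivialize $L$ and choose a vector field $\partial$
which restricts to $d/dt$ on $C$. If $P\in J_{k-1}$, then both $P$ and
$\partial P$ lie in $J_k$. Differentiating the relation for $P$ and
subtracting the relation for $\partial P$ gives $\sum it^{i-1}Pz_i=0$. After at
most $k-s$ such steps, we find that the leading coefficient $z$ of the
relation satisfies $Pz=0$ on $C$ for all $P\in J_s$.

Thus, near a general point of $C$, there are functions $c_b$ on $C$ such that
$Pz=\sum c_bP\varpi_b$ on $C$ for all $P\in\cD_s$. Differentiating once more,
we get $\sum c_b'P\varpi_b=0$ for all $P\in\cD_{s-1}$. So the $c_b$ are
constant, and $z'=z-\sum c_b\varpi_b$ is a section of $\cZ$ whose $s$-jet
vanishes along $C$. Its variation around a loop in $C\setminus D$ is an element
of $\cV$ with the same property, hence is zero. So $z'$ is single-valued on
$X^\circ$. Near $D$ it differs from a holomorphic section by an invariant
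element of $\cV$, so it is holomorphic there. Hence
$z'\in H^0(X,L^{-1})=0$, and $z=0$ in $W$. This proves the claim.

A vector bundle on a curve which is generically generated by global sections
has $h^0\leq\deg+\rk$. So \eqref{degB} and \eqref{inject} give
$$(k-s+1)r\leq(k+1)\kappa-\deg\cE_k-\rho_kd+o(d).$$
Equivalently, $\deg\cE_k+\rho_kd\leq(k+1)(\kappa-r)+sr+o(d)$. Now apply Lemma
\ref{many} and $s\leq2n+2$.
\end{proof}

\section{A foliation of low degree}

We now bound $\deg\cE_k$ from below by studying the symbols of the operators in
$I_k$. The result is:

\begin{proposition}\label{foliation}
Suppose that $d/(g+1)$ is larger than an absolute constant. After passing to a
subdisk, there are a meromorphic vector field $y$ on $X$ and an effective
divisor $\Sigma\subset X$ such that:
\begin{enumerate}
\item $y(\lambda)=1$, and the foliation defined by $y$ has no singular points;
\item $y$ is a section of $T_X(-\log D)(\Sigma)$;
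\item $\Sigma\cdot C_\lambda\leq d/100$, and the support of $D+\Sigma$ is a
disjoint union of sections.
\end{enumerate}
\end{proposition}

The symbol of an operator of order at most $l$ is a section of $\Sym^lT_X$. At
each point it is a binary form, whose linear factors are tangent directions.

\begin{lemma}\label{symbol}
Let $l>n$ and let $P$ be a section of $I_l$ near $q\in D$. Then the symbol of
$P$ at $q$ is divisible by the $(n+1)$st power of the tangent direction $T_qD$.
\end{lemma}

\begin{proof}
Write the symbol as $\sum c_i\,\partial_x^{\,l-i}\partial_\lambda^{\,i}$, where
$D=\{x=0\}$. We must show that $c_i$ vanishes on $D$ for $i\leq n$. The
$i$-fold commutator $R$ of $P$ with $\lambda$ annihilates every period. It is
the sum of $i!\,c_i\,\partial_x^{\,l-i}$ and terms involving lower powers of
$\partial_x$.

Choose a period $\varpi$ which is not fixed by the local monodromy, and expand
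it using \eqref{local} as
$\sum_\beta x^\beta(u_\beta(\lambda)+w_\beta(\lambda)\log x)$, with $\beta>-1$.
Let $\beta$ be the least exponent whose term is not holomorphic. All
$x$-derivatives of this term are again not holomorphic. Modulo holomorphic
functions, the part of $R\varpi$ of exponent $\beta-(l-i)$ is
$i!\,c_i(0,\lambda)$ times one of these derivatives. So $c_i(0,\lambda)=0$.
\end{proof}

The symbols of the $I_l$ form a homogeneous ideal
$\mathfrak a=\bigoplus\mathfrak a_l$ in a polynomial ring in two variables
$\xi,\eta$ over the meromorphic functions on $X$. The Hilbert function of the
quotient is $h(l)=\rho_l-\rho_{l-1}$. We use the following standard fact, the
two-variable case of the theorems of Macaulay and Gotzmann: a nonzero space $U$
of binary forms of one degree satisfies $\dim(\xi U+\eta U)\geq\dim U+1$, with
equality only if $U$ consists of all multiples, in that degree, of a single
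form. Hence $h$ is nonincreasing once $\mathfrak a_l\neq0$. If it then takes a
constant value $m$ on an interval of positive length, there is a form $\sigma$
of degree $m$ such that $\mathfrak a_l=\sigma\cdot\Sym^{l-m}$ throughout the
interval.

\begin{proof}[Proof of Proposition \ref{foliation}]
Take $n=2000$, and let $Q$ be an integer which is large in terms of $n$. We
continue to write $C$ for a general fiber, and put $\Theta=T_X|_C$. This is an
extension of $\cO_C$ by $T_C$. Since $\cE_l/\cE_{l-1}$ is a quotient of
$\Sym^l\Theta$, its degree is at least $-o(d)$. Similarly, line subbundles of
$\Sym^l\Theta$ have degree at most $o(d)$.

\smallskip
{\it Step 1: choice of $k$.}
Proposition \ref{wronskian} and $e\leq2p$ give
$\rho_Q\leq(Q+1)(n+3)+48(n+1)^2+1$. This is less than the rank of $\cD_Q$, so
$\mathfrak a_Q\neq0$. Thus $h$ is nonincreasing from $Q$ onwards, and
$h(Q)\leq Q$. By the pigeonhole principle, $h$ has a constant value $m\leq Q$
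on an interval
$$[k',k]=[Q^i,Q^{i+1}],\qquad2\leq i\leq Q+2.$$
If $m=0$, then $\rho_k=s+r\geq d$ by Lemma \ref{many}, which is impossible for
large $d$. So $m\geq1$. Let $\sigma$ be the corresponding form. On $C$, it
spans a line subbundle of $\Sym^m\Theta$, whose degree we call $-\delta$. For
$q\in C\cap D$, let $\mu_q\leq m$ be the multiplicity of $T_qD$ as a factor of
the fiber $\sigma(q)$ of this subbundle.

\smallskip
{\it Step 2: the lower bound.}
Let $k'<l\leq k$. Modulo torsion, $\cE_l/\cE_{l-1}$ is the rank $m$ bundle
$\Sym^l\Theta/(\sigma\cdot\Sym^{l-m}\Theta)$, which has degree
$(l-m+1)\delta+o(d)$.

The fiber of $\cE_l/\cE_{l-1}$ at $q\in C\cap D$ is the quotient of
$\Sym^l\Theta_q$ by the symbols of local sections of $I_l$. These symbols are
divisible by $\sigma(q)$, and also by $(T_qD)^{n+1}$ by Lemma \ref{symbol}. So
the fiber has dimension at least $m+(n+1-\mu_q)_+$, where $u_+=\max(u,0)$.
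Hence the torsion at $q$ has length at least $(n+1-\mu_q)_+$.

Sum over $l$. The average of $l-m+1$ is at least $k/2$, so
$$\deg\cE_k+\rho_kd\geq
(k-k')\Big(\tfrac k2\,\delta_++md+\sum_q(n+1-\mu_q)_+\Big)-o(d).$$
Compare this with Proposition \ref{wronskian}. Since
$(k+1)/(k-k')\leq1+3/Q$ and $Q$ is large, we obtain
\begin{equation}\label{key}
\tfrac k2\,\delta_++md+\sum_q(n+1-\mu_q)_+\leq(n+1)d+e+\frac dn.
\end{equation}
In particular, $m\leq n+3$ and $\delta\leq2(n+4)d/k$.

\smallskip
{\it Step 3: most multiplicities are large.}
Call $q\in C\cap D$ {\it good} if $\mu_q>m/2$, and let $b$ be the number of
points which are not good. We claim that $b\leq13d/n$.

Suppose first that $m\leq n-3$. The sum in \eqref{key} is at least
$(n+1-m)\nu+bm/2$. By Lemma \ref{nu},
$$md+(n+1-m)\nu\geq(n+1)d+e-o(d).$$
So $bm/2\leq d/n+o(d)$, and the claim follows because $m\geq1$. Suppose instead
that $n-2\leq m\leq n+3$. Each point which is not good contributes at least
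$(n-1)/2$ to the sum. So $b(n-1)/2\leq3d+e+d/n\leq6d$, and the claim follows
again. As $\nu\geq d-g$, there are more than $d/2$ good points.

\smallskip
{\it Step 4: the foliation.}
Write $\sigma=\prod\sigma_i^{\,i}$, with the $\sigma_i$ squarefree and pairwise
coprime. These properties persist on the general fiber $C$. Let $-\delta_i$ be
the degree of the line subbundle spanned by $\sigma_i$ on $C$. A product of
nowhere vanishing forms vanishes nowhere, so $\sum i\delta_i=\delta$. Also
$\delta_i\geq-o(d)$. Thus each $\delta_i$, and their sum, is at most
$\delta+o(d)$.

It follows that the discriminant of $\prod\sigma_i$ has at most
$2m\delta_++o(d)<d/2$ zeros on $C$. So the multiplicities of the factors of
$\sigma$ take their generic values at some good point. Therefore $\sigma$ has a
linear factor of multiplicity greater than $m/2$. Such a factor is unique. It
is one of the $\sigma_i$, and it defines a foliation on $X$.

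At every good point $q$, the tangent line of the foliation equals $T_qD$,
because both are factors of $\sigma(q)$ of multiplicity greater than $m/2$. In
particular the foliation is generically transverse to $C$, so it is spanned by
a meromorphic vector field $y$ with $y(\lambda)=1$. The number of poles of $y$
on $C$ is $\delta_i\leq\delta+o(d)$. Since $C$ is general, every component of
$D$ through a good point is a leaf.

Let $\Sigma$ be the sum of the polar divisor of $y$ and the components of $D$
which are not leaves. Its degree on $C$ is at most
$2(n+4)d/k+13d/n+o(d)\leq d/100$. Shrinking the disk around a general point
gives the remaining assertions.
\end{proof}

\section{Trivializing the base}

Fix $y$ and $\Sigma$ as in Proposition \ref{foliation}. We regard sections of
$K_{X/\Delta}\otimes L$ as relative $1$-forms with values in $\cH$. The Lie
derivative $\cL_y$ acts on $\cH$-valued relative $1$-forms. It induces the
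Gauss--Manin derivative $\nabla=d/d\lambda$ on
$H^1(C_\lambda\setminus(D\cup\Sigma),V)$, a space which contains $H$.

Let $Z$ be a divisor supported on $\Sigma$. We say that an $\cH$-valued form
has {\it poles bounded by $Z$} if it is holomorphic off $D\cup\Sigma$, and if
near each component $\{x=0\}$ of $D\cup\Sigma$ its coefficients in a flat frame
are $x^{-\operatorname{mult}Z}dx$ times functions of the form \eqref{local}.
Off $D$, these functions are required to be holomorphic. The forms $f_a$ have
poles bounded by $0$. If $y=\partial_\lambda+w\,\partial_x$, then
$$\cL_y(F\,dx)=\big(\partial_\lambda F+\partial_x(wF)\big)\,dx.$$
So by Proposition \ref{foliation}(2), applying $\cL_y$ increases the bound on
the poles by at most $2\Sigma$.

We will use the following observation twice. Suppose that a form $\phi$ on a
fiber has coefficients of the form \eqref{local} at $q\in D$. Then
$\int_q^x\phi$ converges, and is a single-valued section of $\cH$ near $q$. Its
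coefficients are $O(|x|^{1-\alpha}|\log x|)$, so its image in $L^{-1}$ is
$O(|x|^{1-2\alpha}|\log x|^2)$. Since $1-2\alpha>-1$,
\begin{equation}\label{primitive}
\textrm{the image of }\textstyle\int_q^x\phi\textrm{ in }L^{-1}
\textrm{ is holomorphic at }q.
\end{equation}

\begin{lemma}\label{yukawa}
If $f_a$ vanishes along $4\Sigma$ on some fiber $C=C_{\lambda_0}$, then
$N^2a=0$.
\end{lemma}

\begin{proof}
As $L(-4\Sigma)$ has positive degree on the fibers, $f_a|_C$ extends to a
section $f$ of $K_{X/\Delta}\otimes L(-4\Sigma)$. The form $\cL_y^2f$ has poles
bounded by $0$, and it represents $\nabla^2[f]\in H$. By \eqref{primitive}, it
has local primitives on $C$ whose images in $L^{-1}$ are holomorphic. The
differences of these primitives form a \v Cech cocycle for its class, and that
cocycle becomes a coboundary in $L^{-1}$. So $\nabla^2[f]$ is orthogonal to
$H^{2,0}(S_{\lambda_0})$.

By Griffiths transversality, the pairing of $\nabla^2[f]$ with $H^{2,0}$ at
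$\lambda_0$ depends only on $f|_C$. So we may replace $f$ by $f_a$. By
\eqref{quadratic} and Hodge type, we get $0=N^2a\cdot[f_{a'}]=N^2a\cdot a'$ for
all $a'\in A$. As $N^2a\in H^{0,2}(S_0)$, it vanishes.
\end{proof}

Let $\theta$ be the Kodaira--Spencer map of the elliptic fibers in the
direction $y$. It is the meromorphic section of $L^{-2}$ given locally by
$\langle\nabla_y\omega,\omega\rangle$. By \eqref{local}, its pole at a point of
a fiber has order at most $2\alpha+\operatorname{mult}\Sigma$. Therefore
\begin{equation}\label{theta}
\theta=0\quad\textrm{whenever}\quad
2\textstyle\sum\alpha+\Sigma\cdot C_\lambda<2d.
\end{equation}

\begin{lemma}\label{linear}
If $N^2a=0$, then $\cL_y^2f_a=0$.
\end{lemma}

\begin{proof}
Work on any fiber $C$. The form $\phi=\cL_y^2f_a$ has poles bounded by
$4\Sigma$, and its class is $N^2a=0$. So $\phi=d\psi$ for a single-valued
holomorphic section $\psi$ of $\cH$ on $C\setminus(D\cup\Sigma)$.

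At a point $q\in D\setminus\Sigma$, the section $\psi$ is the sum of
$\int_q^x\phi$ and an invariant flat section. So its image in $L^{-1}$ is
holomorphic there, by \eqref{primitive}. At a point where $4\Sigma$ has
multiplicity $l>0$, the coefficients of $\psi$ are
$O(|x|^{1-\alpha-l}|\log x|^2)$, so its image has a pole of order at most $l$.
The image is thus a section of $L^{-1}(4\Sigma)$, which has negative degree.
Hence $\psi$ takes values in $L$.

Write $\psi=u\,\omega$ locally. At $q\in D\setminus\Sigma$, the function $u$
vanishes. Indeed, for type $I_b$ the coefficients of $\psi$ are bounded, while
one period grows like $\log x$. For the other types they are
$O(|x|^{1-\alpha}|\log x|)$, while one period has size $|x|^{-\alpha}$. At a
point of $\Sigma$, the same comparison gives $\operatorname{ord}u\geq1-l$. So
$$\psi\in H^0(C,L(4\Sigma-D)).$$
If $\nu>1.04\,d$, this bundle has negative degree and $\psi=0$.

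Otherwise $\sum\alpha\leq\frac56\nu<0.87\,d$. Then $\theta=0$ by \eqref{theta},
so $\cL_y$ preserves $L$-valued forms. Thus both $\psi$ and $d\psi=\phi$ take
values in $L$. But $j$ is nonconstant on $C$ by \eqref{alpha}, so $L$ is not a
flat subbundle of $\cH|_C$. Again $\psi=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{straight}]
Fix a fiber $C=C_{\lambda_0}$. Let $A'\subset A$ be the subspace of those $a$
for which $f_a|_C$ vanishes along $4\Sigma$. It is identified with the complete
linear system $H^0(C,K\otimes L(-4\Sigma))$, which is very ample. For $a\in A'$
put
$$\gamma_a=f_a-(\lambda-\lambda_0)\,\cL_yf_a.$$
This is a meromorphic $\cH$-valued form which agrees with $f_a$ on $C$. By
Lemmas \ref{yukawa} and \ref{linear}, $\cL_y\gamma_a=0$.

The forms $\gamma_a$ are pointwise proportional on $C$, where they take values
in $L$. They are invariant under the flow of $y$, so they are proportional
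everywhere. Their ratios are meromorphic functions on $X$ which are constant
along the leaves. The foliation is nonsingular, so these functions depend
locally on one variable. Hence they define a holomorphic map from $X$ to
projective space. This map embeds $C$, and its image is $C$, because the leaves
meeting $C$ fill an open set. After shrinking $\Delta$, we obtain an
isomorphism
$$X\simeq C\times\Delta,\qquad y=\partial_\lambda.$$

Next, every component of $D$ is a leaf. Suppose that $D_0$ is not. Then some
leaf $\{q\}\times\Delta$ meets $D_0$ transversely, where $(q,\lambda_0)$ lies
off $D\cup\Sigma$ and some $f_a$ with $a\in A'$ is nonzero there. Along this
leaf, $\gamma_a$ gives a single-valued flat section of $V$, whose value at
$\lambda_0$ is a nonzero vector of $L$. This vector is fixed by a conjugate of
the local monodromy around $D_0$, which is real and nontrivial. That is
impossible.

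So $D$ and $V$ are pulled back from $C$, and we may take $\Sigma=0$. If
$\theta=0$, then the subbundle $L\subset\cH$ is also pulled back from $C$, and
$H^{2,0}(S_\lambda)$ is constant. This contradicts $N|_A\neq0$. So
$\theta\neq0$. By \eqref{theta} and \eqref{alpha}, $j$ is constant on each
$C_\lambda$, and it varies with $\lambda$. The monodromy of $V$ then lies in
the automorphism group $\{\pm1\}$ of a general elliptic curve. It defines a
fixed double cover $\widetilde C\to C$, and $S_\lambda$ is the twist of the
elliptic curve of invariant $j(\lambda)$ by this cover.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Replace the base by a small ball $U$ over which the family is equisingular and
the period map $U\to\bD_G$ is a submersion. Let $v$ be a tangent vector to $U$
whose image in $\bD_G$ is nonzero, at a Hodge filtration $F$. That image is an
element $N\in\mathfrak g^{-1,1}$. Since
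$\mathfrak g+F^0\mathfrak g_\C=\mathfrak g_\C$, the arc $\exp(\lambda N)F$ lies
in $\bD_G$ for small $\lambda$. Lift it to an arc in $U$ tangent to $v$. The
family over the lift is straight, so Theorem \ref{straight} applies.

The monodromy of $V$ is constant over $U$, so it lies in $\{\pm1\}$ for every
member of the family. Every member is therefore the twist of an elliptic curve
by a double cover with $2d$ branch points, and we obtain a holomorphic map from
$U$ to the deformation space of such a cover. This map is constant on an open
part of each arc above, hence on the whole arc. The vectors $v$ are dense in
the tangent bundle of $U$, so the map is constant.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Surfaces in a family of product type have only singular fibers of type $I_0^*$,
which gives (1). For (2), twist a fixed elliptic curve $E$ by the given double
covers. Up to classes of curves, the second cohomology of the resulting surface
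is $H^1(E)\otimes H^1(\widetilde C)^-$. A totally geodesic complex submanifold
of Siegel space is locally the orbit of a semisimple group whose Lie algebra has
Hodge type $\{(-1,1),(0,0),(1,-1)\}$. So this family of surfaces is special. By
Theorem \ref{main} the double cover is constant over an open set, which is a
contradiction.
\end{proof}

The assumption on $d/(g+1)$ allowed us to neglect the degree of $T_C$
throughout. For non-isotrivial surfaces, we do not know whether anything of the
kind is needed:

\begin{question}
Are there only finitely many pairs $(g,d)$ for which $F_{g,d}$ contains a
special family of non-isotrivial elliptic surfaces?
\end{question}

\end{document}
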